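\documentclass{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\wto}{\rightharpoonup}
\renewcommand{\d}{\,\mathrm{d}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\emph{#1}}

\title[Brinkman's law for arbitrary closed sets]{Brinkman's law for solenoidal fields that vanish on arbitrary closed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

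\begin{document}

\begin{abstract}
Let $\Omega_k$ be any sequence of open subsets of a ball in $\R^n$. We prove that for $n=2,3$ the Stokes problems on $\Omega_k$ with no-slip condition converge along a subsequence to a Brinkman system. Its friction term is comparable, with explicit constants, to the measure that governs the scalar Dirichlet problems, and in the plane it is exactly twice this measure. We also show that in every dimension $n\geq4$ the limit can be non-local.
\end{abstract}
\maketitle

\section{Introduction}

\noindent This paper is concerned with the no-slip condition for an incompressible fluid on a closed set about which nothing is assumed, and with what becomes of this condition when the set varies. Throughout, $O\subseteq\R^n$, $n\geq2$, is an open ball, $\Omega\subseteq O$ is open, and $D=\R^n\setminus\Omega$. Functions are real-valued, Sobolev functions are identified with their quasi-continuous representatives, and $\|\cdot\|$ is the $L^2$-norm.

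For a fixed set, the meaning of `$v=0$ on $D$' is a matter of capacity. By the theorem of Havin and Bagby \cite[Thm.~9.1.3]{AH}, a function $v\in H^1(\R^n)$ belongs to $H^1_0(\Omega)$ if and only if it vanishes quasi-everywhere on $D$. Egert and Tolksdorf \cite{ET} have given an intrinsic version for functions that vanish on only a part of the boundary. This class of boundary conditions is not closed under limits, since many tiny holes can produce a potential \cite{CM}. For scalar functions the closure is known, and it is again described by capacity.

To state this precisely, let $X_k$ be closed subspaces of $H^1_0(O)^m$ and let $\mathfrak a$ be a bounded, coercive quadratic form. We say that $\mathfrak a$ on $X_k$ \emph{converges} to $\cE\colon H^1_0(O)^m\to[0,\infty]$ if it $\Gamma$-converges for the weak topology. This means that $\liminf\mathfrak a(u_k)\geq\cE(u)$ whenever $X_k\ni u_k\wto u$ along a subsequence, and that each $u$ with $\cE(u)<\infty$ has an \emph{optimal sequence} $X_k\ni u_k\wto u$ with $\mathfrak a(u_k)\to\cE(u)$. Convergent subsequences always exist and their limits are quadratic forms. If moreover $f_k\to f$ in $H^{-1}(O)^m$, then the minimizers of $\mathfrak a(u)-2\langle f_k,u\rangle$ on $X_k$ converge weakly to that of $\cE(u)-2\langle f,u\rangle$, and the minima converge as well \cite{DM}.

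\begin{proposition}[Dal Maso and Mosco \cite{DMM}]\label{prop:DMM}
Every sequence of open sets $\Omega_k\subseteq O$ has a subsequence along which the Dirichlet integral on $H^1_0(\Omega_k)$ converges to
\begin{align}\label{eq:scalar}
 v\mapsto\int_O|\nabla v|^2\d x+\int_O v^2\d\mu,
\end{align}
where $\mu$ is a Borel measure with values in $[0,\infty]$ that vanishes on sets of capacity zero.
\end{proposition}

The same holds for elliptic systems, with a matrix in front of $\mu$ \cite{CG,DMT}. The oldest problem of this kind, however, comes with a constraint. By the \emph{Stokes energy} of $\Omega$ we mean the Dirichlet integral on
\[
 V(\Omega):=\{u\in H^1_0(\Omega)^n:\Div u=0\}.
\]
Brinkman \cite{Br} proposed that slow flow through a swarm of obstacles obeys the Stokes system with an additional friction term, which in the present notation reads
\begin{align}\label{eq:Brinkman}
 -\Delta u+Mu\,\mu+\nabla p=f,\qquad\Div u=0.
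\end{align}
Allaire \cite{Al} derived this law for periodic holes, and more generally under hypotheses that include a uniformly bounded restriction operator for solenoidal fields. Well-separated balls are treated in \cite{DGR,Hi}, and random balls that may overlap in \cite{GH}. All these proofs use the geometry of the obstacles to repair the divergence of a field that has been cut off. For general obstacles there is no uniform bound for solutions of $\Div v=g$, and to our knowledge no counterpart of Proposition~\ref{prop:DMM} has been available.

The purpose of this paper is to prove that in dimensions two and three \eqref{eq:Brinkman} is the only possible limit, whatever the size, shape and position of the obstacles.

The restriction on the dimension is necessary. Obstacles may be hollow, and a network of thin pipes can carry fluid from one place to a distant one. For $n\geq4$ such a network can have small capacity and still conduct well, and it then leaves a non-local term in the limit. In $\R^3$ the capacity of a pipe decreases only logarithmically with its radius. This rules out the phenomenon, but narrowly: the proof comes down to the divergence of the harmonic series.

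\section{The main result}

\noindent Our main theorem reads as follows.

\begin{theorem}\label{thm:main}
Let $\Omega_k\subseteq O$ be open sets for which the scalar Dirichlet integrals converge to \eqref{eq:scalar}.
\begin{enumerate}
\item[(i)] If $n\in\{2,3\}$, then along a subsequence the Stokes energies of $\Omega_k$ converge to
\begin{align}\label{eq:limit}
 \cE(u)=\int_O|\nabla u|^2\d x+\int_O Mu\cdot u\d\mu\quad\text{if }\Div u=0,
\end{align}
and $\cE(u)=\infty$ otherwise. Here $M$ is a Borel field of symmetric matrices with
\[
 I\leq M\leq c_nI\quad\text{and}\quad\tr M^{-1}\leq n-1,\qquad c_2=2,\quad c_3=\tfrac{3\pi}{4}.
\]
\item[(ii)] If $n=2$, then $M=2I$ and the whole sequence converges.
\item[(iii)] If $n\geq4$, then the sets can be chosen such that the Stokes energies converge to a form $\cE$ whose domain contains fields $u^\pm$ with disjoint supports and $\cE(u^++u^-)\neq\cE(u^+-u^-)$. In particular, $\cE$ is not of the form \eqref{eq:limit} for any measure and any matrix field.
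\end{enumerate}
\end{theorem}

\begin{remark}
For periodic balls of critical size in $\R^3$ one has $M=\frac32I$ by \cite{Al,CM}, so the bound for the trace is attained. We do not know the best value of $c_3$. For periodic holes in the plane, independence of their shape was observed in \cite{Al}.
\end{remark}

Stationary Navier--Stokes flows $u_k\in V(\Omega_k)$ with a fixed force $f$ solve the Stokes problem with force $f-\Div(u_k\otimes u_k)$. For $n\leq3$ this force converges in $H^{-1}$ whenever $u_k$ converges weakly in $H^1$. Hence, along the subsequence in (i), their weak cluster points solve \eqref{eq:Brinkman} with the convective term added. The theorem also transfers every stability result for the Laplacian under perturbations of the domain, such as the one in \cite{Sv}, to the Stokes system.

\begin{corollary}
Let $n\in\{2,3\}$ and suppose that the Dirichlet integral on $H^1_0(\Omega_k)$ converges to that on $H^1_0(\Omega)$. Then for every $f\in H^{-1}(O)^n$ the solutions of the Stokes problem in $\Omega_k$ converge strongly in $H^1$ to the solution in $\Omega$.
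\end{corollary}

Indeed, in this case the second integral in \eqref{eq:limit} vanishes on $H^1_0(\Omega)^n$ and is infinite elsewhere.

The main ingredient in Theorem~\ref{thm:main} is a substitute for Bogovski\u{\i}'s estimate that holds uniformly in all open sets. Let $h=h_\Omega\in H^1_0(\Omega)$ be the \emph{torsion function}, that is, the solution of $-\Delta h=1$ in $\Omega$.

\begin{proposition}\label{prop:key}
Let $n\in\{2,3\}$ and let $O$ be the unit ball. For all open $\Omega\subseteq O$, all $u\in H^1_0(\Omega)^n$ and all $\eta\in(0,1)$,
\[
 \inf_{\substack{v\in C_0^\infty(\Omega)^n\\ \Div v=0}}\|\nabla(u-v)\|\leq C\|\nabla u\|_{L^2(\{h\leq\eta\})}+C\eta\|\nabla u\|+C_\eta\|\Div u\|,
\]
where $C$ is an absolute constant and $C_\eta$ depends only on $\eta$.
\end{proposition}

\begin{remark}
Letting $\eta\to0$, we see that parts (i) and (ii) are not affected if $V(\Omega_k)$ is replaced by the closure of the solenoidal test fields. For the history of this distinction see \cite{He,DW} and \cite[Sec.~III.4]{Ga}.
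\end{remark}

Section~\ref{Sec:Pre} collects preliminaries. In Section~\ref{Sec:Pressure} we estimate the pressure at places where $D$ has small capacity, and in Section~\ref{Sec:Key} we deduce Proposition~\ref{prop:key}. Parts (i) and (ii) of the theorem are proved in Section~\ref{Sec:Proof}, and part (iii) in Section~\ref{Sec:Example}. Until the end of Section~\ref{Sec:Proof} we assume, by scaling, that $O$ is the unit ball. Implicit constants depend only on $n$.

\section{Capacities and shadows}\label{Sec:Pre}

\noindent For a compact subset $E$ of an open ball $B$ let $\capa(E,B)$ be the infimum of $\|\nabla\varphi\|^2$ over all $\varphi\in C_0^\infty(B)$ with $0\leq\varphi\leq1$ and $\varphi=1$ near $E$. Put
\[
 \gamma(x,r):=r^{2-n}\capa\big(D\cap\cl B(x,r),B(x,2r)\big).
\]
This quantity is bounded and upper semicontinuous in $x$. We use three classical facts \cite{AH,Ma}. First, by a cut-off argument,
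\begin{align}\label{eq:doubling}
 \gamma(x,r)\lesssim(s/r)^n\gamma(y,s)\qquad\text{if }B(x,r)\subseteq B(y,s).
\end{align}
Second, if $v\in H^1(B(x,2r))$ vanishes quasi-everywhere on $D\cap\cl B(x,r)$, then
\begin{align}\label{eq:Poincare}
 \gamma(x,r)\int_{B(x,r)}|v|^2\lesssim r^2\int_{B(x,2r)}|\nabla v|^2.
\end{align}
Third, if $v$ is in addition non-negative and subharmonic, then
\begin{align}\label{eq:growth}
 \sup_{B(x,r)}v\leq\big(1-c\gamma(x,r)\big)\sup_{B(x,2r)}v.
\end{align}
This follows by comparison with the equilibrium potential, since the Green function of $B(x,2r)$ is at least $cr^{2-n}$ on $\cl B(x,r)\times\cl B(x,r)$.

The first lemma says that adding to $D$ the points with a large Wiener sum costs little capacity.

\begin{lemma}\label{lem:enlarge}
The set $E_r:=D\cup\{y:\sum_{i\geq0}\gamma(y,2^{-i}r)\geq1\}$ is closed, and for $s\geq r$ we have $\capa(E_r\cap\cl B(x,s),B(x,4s))\lesssim s^{n-2}\gamma(x,2s)$.
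\end{lemma}

\begin{proof}
The sum is locally finite on $\Omega$, hence upper semicontinuous there. Let $\varphi$ be the equilibrium potential of $D\cap\cl B(x,2s)$ in $B(x,4s)$. Iterating \eqref{eq:growth} for $1-\varphi$ gives $\varphi\geq1-e^{-c}$ quasi-everywhere on $E_r\cap\cl B(x,s)$.
\end{proof}

\begin{lemma}\label{lem:torsion}
For $u\in H^1_0(\Omega)$ we have
\begin{align}\label{eq:torsion}
 \int_\Omega u^2\Big(\frac1h+\frac{|\nabla h|^2}{h^2}\Big)\lesssim\|\nabla u\|^2.
\end{align}
Moreover, for each $\eta'>0$ there is $\Lambda$, independent of $\Omega$, such that $\sum_{i=0}^j\gamma(x,2^{-i})>\Lambda$ implies $h\leq\eta'$ on $B(x,2^{-j})$.
\end{lemma}

\begin{proof}
For \eqref{eq:torsion}, test $-\Delta h=1$ with $u^2/h$, where $u\in C_0^\infty(\Omega)$. Next, let $m(r)\leq1$ be the supremum of $h$ on $B(x,r)$. Applying \eqref{eq:growth} to the positive part of $h+(|\cdot-x|^2-4r^2)/(2n)$ gives $m(r)\leq(1-c\gamma(x,r))m(2r)+r^2$. Since $\gamma$ is bounded, iteration yields $m(2^{-j})\lesssim\sum_{i\geq0}4^{-i}\min(1,e^{Ci-c\Lambda})$, which tends to $0$ as $\Lambda\to\infty$.
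\end{proof}

Let $S=S^{n-1}$. The \emph{shadow} of a function $\varphi\geq0$ in the direction $\theta\in S$ is
\[
 \varphi^\theta(x):=\operatorname*{ess\,sup}_{t\in\R}\varphi(x+t\theta).
\]
It is constant along $\theta$, so $\theta\varphi^\theta$ is solenoidal. Taking shadows loses half a derivative, and averaging over directions regains it.

\begin{lemma}\label{lem:shadow}
Let $\varphi\in H^1(\R^n)$ have compact support and $0\leq\varphi\leq1$. Then
\begin{align}\label{eq:shadow}
 \|\varphi^\theta\|^2_{L^2(\theta^\perp)}\leq\|\varphi\|\|\nabla\varphi\|,\qquad 2\|\varphi^\theta\|^2_{\dot H^{1/2}(\theta^\perp)}\leq\|\nabla\varphi\|^2.
\end{align}
For $e\in S$ the field $Z:=n\fint_S\theta(\theta\cdot e)\varphi^\theta\d\theta$ is solenoidal, is bounded by $n$, equals $e$ on each open set on which $\varphi=1$, and satisfies
\[
 \|\nabla Z\|^2\leq c_n\|\nabla\varphi\|^2,\qquad c_n:=\frac{\pi n|S^{n-2}|}{(n-1)|S^{n-1}|}.
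\]
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:shadow} is the fundamental theorem of calculus on lines. The function $\varphi^\theta$ is the trace on $\theta^\perp$ of the Steiner symmetrization of $\varphi$, whose Dirichlet integral is at most $\|\nabla\varphi\|^2$. Each half-space contributes at least $\|\varphi^\theta\|^2_{\dot H^{1/2}}$ to it, which is the second bound.

Only the last claim about $Z$ needs a proof. Let $\zeta=\Div G$ for a matrix-valued test function $G$. The Fourier transform of $y\mapsto\int\zeta(y+t\theta)\d t$ on $\theta^\perp$ is the restriction of $\hat\zeta$. By \eqref{eq:shadow} and the Cauchy--Schwarz inequality,
\begin{align*}
 \Big|\int Z\cdot\zeta\Big|^2\leq\frac{n\|\nabla\varphi\|^2}{2|S|}\,(2\pi)^{1-n}\int_S\int_{\theta^\perp}\frac{|\theta\cdot\hat\zeta(\xi)|^2}{|\xi|}\d\xi\d\theta.
\end{align*}
The double integral equals
\[
 \int_{\R^n}\frac1{|\xi|^2}\int_{S\cap\xi^\perp}|\theta\cdot\hat\zeta(\xi)|^2\d\theta\d\xi\leq\frac{|S^{n-2}|}{n-1}(2\pi)^n\|G\|^2.\qedhere
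\]
\end{proof}

We also need the velocity averaging lemma of Golse, Lions, Perthame and Sentis \cite{GLPS} in the form
\begin{align}\label{eq:averaging}
 \Big\|\int_Sg_\theta\d\theta\Big\|^2_{H^{s+1/2}(\R^n)}\lesssim\int_S\|g_\theta\|_{H^s}^2+\|\theta\cdot\nabla g_\theta\|_{H^s}^2\d\theta.
\end{align}
It follows from Plancherel's theorem and $\int_S(1+(\theta\cdot\xi)^2)^{-1}\d\theta\lesssim(1+|\xi|)^{-1}$.

\section{The pressure on thin cubes}\label{Sec:Pressure}

\noindent In this section $n\in\{2,3\}$ and $\Omega$ has smooth boundary. No constant will depend on the smoothness.

By a cube we mean a dyadic cube $Q$ of side length $\ell(Q)\leq1$. Its center is $x_Q$, and $B_Q:=B(x_Q,8\ell(Q))$. Two cubes are \emph{neighbors}, $Q\sim Q'$, if their closures meet and $\ell(Q')/\ell(Q)\in\{\frac12,1,2\}$. We call $Q$ \emph{thin} if $\gamma(x_Q,64\ell(Q))\leq\delta$ and \emph{thick} otherwise. Here $\delta>0$ is an absolute constant, subject to finitely many smallness conditions. The first of these is that all cubes of side length $1$ are thick. A thin cube with a thick neighbor is called \emph{critical}, and $\cC$ denotes the set of critical cubes. Finally, put
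\[
 \gamma_Q:=\gamma(x_Q,256\ell(Q)),\qquad\omega_Q:=\max_{R\supseteq Q}\frac{\ell(Q)}{\ell(R)}\gamma_R,\qquad\kappa_Q:=\frac{\gamma_Q}{\omega_Q},
\]
with $0/0=0$. Then $\gamma_Q\lesssim\kappa_Q\leq1$, and \eqref{eq:doubling} shows that $\gamma_Q\gtrsim1$ for $Q\in\cC$.

\begin{lemma}\label{lem:packing}
For every cube $R$ we have $\sum_{Q\subseteq R\text{ thin}}\kappa_Q^{1/4}|Q|\lesssim|R|$. Moreover, $\sum_Q\omega_Q1_{B_Q\setminus E_{\ell(Q)}}\lesssim1$.
\end{lemma}

\begin{proof}
Passing to maximal thin subcubes, we may assume that $R$ is thin. Let $\varphi$ be the equilibrium potential belonging to $t:=\gamma(x_R,64\ell(R))$, and note that $t\leq\delta$ and $t\lesssim\gamma_R$. We have $\|\varphi\|^2\lesssim t|R|$. So, if $\delta$ is small, the maximal subcubes of $R$ on which the mean of $\varphi$ exceeds $\frac12$ cover at most half of $R$. Let $Q\subseteq R$ lie in none of them and let $\ell(Q)=2^{-i}\ell(R)$ with $i\geq3$. Then \eqref{eq:Poincare} for $1-\varphi$ gives
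\[
 \gamma_Q|Q|\lesssim\ell(Q)^2\int_{B(x_Q,512\ell(Q))}|\nabla\varphi|^2.
\]
Summing over these $Q$ for fixed $i$ yields $\sum\gamma_Q|Q|\lesssim4^{-i}\gamma_R|R|$. Since $\omega_Q\geq2^{-i}\gamma_R$, we get $\sum\kappa_Q|Q|\lesssim2^{-i}|R|$ and, by H\"older's inequality, $\sum\kappa_Q^{1/4}|Q|\lesssim2^{-i/4}|R|$. For $i<3$ this is trivial. Now sum over $i$ and repeat the argument inside the maximal cubes.

For the second claim fix $y\in\Omega$, and let $r\leq1$ be the largest dyadic number with $y\notin E_r$. If $y\in B_Q$, then $\omega_Q\lesssim\sum_{m\geq0}2^{-m}\gamma(y,2^{m+9}\ell(Q))$ by \eqref{eq:doubling}. Summing over such $Q$ with $\ell(Q)\leq r$ gives at most a multiple of $\sum_m2^{-m}(m+10)$.
\end{proof}

By Carleson's embedding theorem, the first claim implies
\begin{align}\label{eq:Carleson}
 \sum_{Q\in\cC}|Q|\Big(\fint_Q|g|\Big)^2\lesssim\sum_{Q\text{ thin}}\kappa_Q^{1/4}|Q|\Big(\fint_Q|g|\Big)^2\lesssim\|g\|^2.
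\end{align}

The next lemma is a variant of the Hardy inequality with capacitary distance proved in \cite{CX}. We give a direct proof, based on the absorption trick of Wannebo \cite{Wa}.

\begin{lemma}\label{lem:Hardy}
For a Lipschitz field $u$ with compact support in $\Omega$ and for $Q\in\cC$ put $a_Q(u):=|Q|^{-1/2}\sum_{\cC\ni Q'\sim Q}\int_{\partial Q'}|u|$. Then $\sum_{Q\in\cC}a_Q(u)^2\lesssim\|\nabla u\|^2$.
\end{lemma}

\begin{proof}
In view of $\int_{\partial Q}|u|\lesssim\int_Q(|u|/\ell(Q)+|\nabla u|)$ and \eqref{eq:Carleson}, it suffices to bound $\sum\ell(Q)^{-2}\int_Q|u|^2$ over a finite subfamily of $\cC$. Let $\varrho(x)=\exp(-\sqrt{1+|x|^2})$ and $n_j(x):=c\sum\varrho(2^j(x-x_Q))$, where the sum runs over the cubes of the subfamily with side length $2^{-j}$, and $c$ is such that $n_j\leq1$.

We have $|\nabla\varrho|\leq\varrho$ and $\Delta\varrho\geq\varrho/2-C1_{B(0,256)}$. Integration by parts and \eqref{eq:Poincare} therefore give
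\[
 4^j\int|v|^2n_j\lesssim\int|\nabla v|^2n_j\qquad(v\in H^1_0(\Omega)^n).
\]
Put $N_j:=\sum_{i\geq j}n_i$ and $m:=\sum_j2^jn_j$, so that $|\nabla N_j|\leq m$. Take $v=ue^{-\beta N_j}$ with $0<\beta\leq1$ and sum over $j$. Since $\sum_jn_je^{-2\beta N_j}\leq1/(2\beta)$, we obtain
\[
 \int|u|^2\sum_j4^jn_je^{-2\beta N_j}\lesssim\frac1\beta\|\nabla u\|^2+\beta\int|u|^2m^2.
\]
At a given point, the indices with $2^j\geq m/4$ satisfy $N_j\leq2^{-j}m\leq4$ and contribute at least $m/2$ to $m$. So the inner sum on the left is at least $e^{-8}m^2/8$. For small $\beta$ we conclude that $\int|u|^2m^2\lesssim\|\nabla u\|^2$, which proves the claim.
\end{proof}

Now suppose that $p\in L^2_{\mathrm{loc}}(\Omega)$ and $F\in L^2(\R^n)^{n\times n}$ satisfy
\begin{align}\label{eq:pressure}
 \int p\Div v=\int F:\nabla v\qquad\text{and}\qquad\int F:\nabla^2q=0
\end{align}
for all $v\in H^1(\R^n)^n$ with compact support in $\Omega$ and all $q\in C_0^\infty(\R^n)$. In particular, $p$ is harmonic in $\Omega$. Even a thin cube can contain closed cavities, in which $p$ is not controlled by $F$. We shall therefore average $p$ only over points from which most directions are unobstructed.

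\begin{proposition}\label{prop:pressure}
For each thin cube $Q$ there are a function $P_Q$ on $\cl Q$ and a number $\ep_Q\geq0$ with the following properties.
\begin{enumerate}
\item[(a)] If $B(x_Q,64\ell(Q))\subseteq\Omega$, then $P_Q=p$ on $Q$.
\item[(b)] Let $Q\sim Q'$ be thin, $x\in\cl Q$ and $x'\in\cl{Q'}$. If $x=x'$ or $Q\in\cC$, then $|P_Q(x)-P_{Q'}(x')|\lesssim\ep_Q$.
\item[(c)] $\sum\ep_Q^2|Q|\leq\|\sum\ep_Q1_Q\|^2\lesssim\|F\|^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
The argument has four steps.

\step{Step 1: Definitions.} By Lemma~\ref{lem:enlarge}, for each cube $R$ there is $\varphi_R\in C_0^\infty(4B_R)$ with values in $[0,1]$, equal to $1$ near $E_{\ell(R)}\cap\cl{B_R}$, such that
\[
 \ell(R)^{2-n}\|\nabla\varphi_R\|^2\lesssim\gamma(x_R,16\ell(R)).
\]
If the right-hand side vanishes, then that set is empty because $\Omega$ is smooth, and $\varphi_R=0$. Fix a radial probability density in $C_0^\infty(B(0,1))$ and let $\psi^0_{Q,x}$ be its rescaling to $B(x,\ell(Q))$. With an absolute constant $\ep_0\in(0,1)$ to be chosen in Step~2, define for thin $Q$
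\[
 \chi_Q:=\Big(1-\frac1{\ep_0}\sum_{R\sim Q}\fint_S\varphi_R^\theta\d\theta\Big)_+,\qquad\psi_{Q,x}:=\frac{\chi_Q\psi^0_{Q,x}}{\int\chi_Q\psi^0_{Q,x}},\qquad P_Q(x):=\int p\,\psi_{Q,x}.
\]
By \eqref{eq:shadow} the denominator is at least $\frac12$ if $\delta$ is small in terms of $\ep_0$. The density $\psi_{Q,x}$ has compact support in $\Omega$, and (a) is the mean value property. Put
\[
 \ep_Q:=\gamma_Q^{1/2}\Big(\frac1{|Q|}\int_{B_Q\setminus E_{\ell(Q)}}|F|^2\Big)^{1/2}+\gamma_Q^{1/4}\Big(\fint_{B_Q}|F|^{4/3}\Big)^{3/4}.
\]

\step{Step 2: Transport along unobstructed lines.} In proving (b) we rescale so that $\ell(Q)=1$. Write $\varphi=\varphi_Q$, $E=E_{\ell(Q)}$, $\psi=\psi_{Q,x}$ and $\beta=\psi_{Q',x'}$, and let $\psi^0,\beta^0$ be the corresponding smooth densities. Both $\psi$ and $\beta$ are bounded independently of $\ep_0$ and are supported in
\[
 \Gamma:=\Big\{y\in\cl B(x_Q,7):\fint_S\varphi^\theta(y)\d\theta\leq\ep_0\Big\}.
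\]
For $\alpha\in L^\infty(\Gamma)$, extended by zero, put
\[
 I_\theta\alpha(y):=\int_0^\infty\alpha(y+s\theta)s^{n-1}\d s,\qquad Y\alpha:=\int_S\varphi^\theta I_\theta\alpha\d\theta.
\]
The kernel of $Y$ at $(y,z)$ is the maximum of $\varphi$ on the line through $y$ and $z$, so $Y$ is symmetric. On $\Gamma$ we have $|Y\alpha|\leq C\ep_0\|\alpha\|_\infty$. Fix $\ep_0$ so small that $|Y\beta|\leq\frac12$ on $\Gamma$ and
\begin{align}\label{eq:alpha}
 \alpha=\psi+\alpha Y\beta-\beta Y\alpha
\end{align}
has a solution with $\|\alpha\|_{L^\infty(\Gamma)}\lesssim1$ by the contraction principle. Symmetry of $Y$ gives $\int\alpha=1$. Define
\[
 b_\theta(z):=\int_0^\infty\!\!\int_0^\infty\alpha(z-s\theta)\beta(z+s'\theta)(s+s')^{n-1}\d s\d s',\qquad v:=\int_S\theta(1-\varphi^\theta)b_\theta\d\theta.
\]
Without the factor $1-\varphi^\theta$ this is Bogovski\u{\i}'s formula \cite[Sec.~III.3]{Ga}. The field $v$ is supported in $\cl B(x_Q,7)$ and vanishes near $E\supseteq D$. Since
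\begin{align}\label{eq:btheta}
 \theta\cdot\nabla b_\theta=\alpha I_\theta\beta-\beta I_{-\theta}\alpha,
\end{align}
we find $\Div v=\alpha(1-Y\beta)-\beta(1-Y\alpha)=\psi-\beta$.

Let $b_\theta^0$ and $v^0$ be defined in the same way from $\psi^0$, $\beta^0$ and $\varphi=0$. They are smooth with uniform bounds. If $x=x'$, then $v^0$ is equivariant under the orthogonal group acting around $x$. It is then the gradient of a radial test function, so that $\int F:\nabla v^0=0$.

\step{Step 3: Proof of (b).} Call a function \emph{small} if on $2B_Q$ it is bounded by a constant and has $H^{1/2}$-norm $\lesssim\gamma_Q^{1/2}$. The Gagliardo form of the norm shows that smallness is preserved by sums, products, multiplication with smooth functions, and composition with Lipschitz maps fixing $0$. Small functions supported in $B_Q$ obey the same bounds on $\R^n$.

By \eqref{eq:shadow} and \eqref{eq:doubling}, $\varphi_R^\theta$ is small for all neighbors $R$ of $Q$ or $Q'$. Hence $\psi-\psi^0$ and $\beta-\beta^0$ are small. The functions $I_\theta\alpha$ and $\theta\cdot\nabla I_\theta\alpha$ are locally bounded, so \eqref{eq:averaging} with $s=0$, applied after a cut-off, shows that $Y\alpha$ is small. The same holds for $Y\beta$. By \eqref{eq:alpha} we have $\alpha=(\psi-\beta Y\alpha)/(1-\min(Y\beta,\frac12))$, so $\alpha-\psi^0$ is small, too.

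From the definition of $b_\theta$ and from \eqref{eq:btheta} we now see that $(1-\varphi^\theta)b_\theta-b^0_\theta$ and its derivative in the direction $\theta$ are small, uniformly in $\theta$. Thus \eqref{eq:averaging} with $s=\frac12$ gives $\|v-v^0\|_{H^1}\lesssim\gamma_Q^{1/2}$. Since $\nabla v=0$ on $E$, \eqref{eq:pressure} yields
\[
 P_Q(x)-P_{Q'}(x')=\int F:\nabla v^0-\int_EF:\nabla v^0+\int_{B_Q\setminus E}F:\nabla(v-v^0).
\]
As $|E\cap B_Q|\leq\|\varphi\|^2\lesssim\gamma_Q$, the last two terms are $\lesssim\ep_Q$. The first one vanishes if $x=x'$, and it is $\lesssim\int_{B_Q}|F|\lesssim\ep_Q$ if $Q\in\cC$.

\step{Step 4: Proof of (c).} Let $g\geq0$, write $g_Q=\fint_Qg$, and put $G:=(\mathcal M|F|^{4/3})^{3/4}$, where $\mathcal M$ is the maximal operator. Since $\gamma_Q=\kappa_Q\omega_Q\lesssim\kappa_Q$,
\[
 \sum\ep_Q\int_Qg\lesssim\Big(\sum\kappa_Q|Q|g_Q^2\Big)^{\frac12}\Big(\sum\omega_Q\int_{B_Q\setminus E_{\ell(Q)}}|F|^2\Big)^{\frac12}+\sum\kappa_Q^{1/4}|Q|g_QG_Q,
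\]
all sums being over thin cubes. By Lemma~\ref{lem:packing} and \eqref{eq:Carleson} this is $\lesssim\|g\|\|F\|$.
\end{proof}

\section{The distance to the solenoidal fields}\label{Sec:Key}

\noindent We now convert a field $u$ into a flow on the graph of critical cubes. The circulating part of this flow does no work against the pressure. The remaining part is controlled by $\Div u$, except where $h$ is small.

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We may assume that $u\in C_0^\infty(\Omega)^n$. Exhausting $\Omega$ by smooth sets, whose torsion functions increase to $h$, we may also assume that $\Omega$ is smooth. Put $g=\Div u$.

\step{Step 1: Duality.} Let $w\in H^1_0(\Omega)^n$ be the component of $u$ orthogonal to the solenoidal test fields, so that we have to bound $\|\nabla w\|$. By de Rham's theorem there is $\tilde p\in L^2_{\mathrm{loc}}(\Omega)$ with $\int\nabla w:\nabla v=\int\tilde p\Div v$ for compactly supported $v$. Then $F:=\nabla w-(\Div w)I$ and $p:=\tilde p-\Div w$ satisfy \eqref{eq:pressure}, and
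\[
 \|\nabla w\|^2=\int(p+\Div w)g,\qquad\|F\|\lesssim\|\nabla w\|.
\]
It thus suffices to bound $|\int pg|$ by $\|F\|$ times the right-hand side in the proposition.

\step{Step 2: Splitting the pressure.} For $Q\in\cC$ put $P(Q):=P_Q(x_Q)$. Let $\sigma_Q$ be $1_Q$ if the parent of $Q$ is thick and $0$ otherwise, minus the indicator functions of the thick children of $Q$.

For $x\in\Omega$ let $Q_0\supset Q_1\supset\dots$ be the cubes containing $x$. The first one is thick, and $P_{Q_j}(x)=p(x)$ for large $j$. With $P_Q:=0$ for thick cubes we therefore have $p(x)=\sum_j(P_{Q_{j+1}}(x)-P_{Q_j}(x))$. Terms with two thin cubes are $O(\ep_{Q_j})$. In a term with exactly one thin cube $Q$, this cube is critical and $P_Q(x)=P(Q)+O(\ep_Q)$. Hence $|p-\sum_{\cC}P(Q)\sigma_Q|\lesssim\sum\ep_Q1_Q$, and Proposition~\ref{prop:pressure} gives
\begin{align}\label{eq:split}
 \Big|\int pg-\sum_{Q\in\cC}P(Q)b(Q)\Big|\lesssim\|F\|\|g\|,\qquad b(Q):=\int\sigma_Qg.
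\end{align}
By \eqref{eq:Carleson} we have $\sum b(Q)^2/|Q|\lesssim\|g\|^2$.

\step{Step 3: A flow on the critical cubes.} We claim that there is a finitely supported antisymmetric function $c$ on pairs of neighboring critical cubes with
\begin{align}\label{eq:flow}
 \sum_{Q'}c(Q,Q')=b(Q),\qquad|c(Q,Q')|\lesssim|Q|^{1/2}a_Q(u).
\end{align}
Choose $m$ so large that all cubes of side length at most $2^{-m}$ that touch $\supp u$ are thin and not critical. By the divergence theorem, $b(Q)$ is the integral of $(\sigma_Q(z^-)-\sigma_Q(z^+))\,u(z)\cdot\nu$ over the faces of the grid of size $2^{-m}$. Here $z^\pm$ denote the two sides of the face at $z$, and $\nu$ points from $z^-$ to $z^+$.

Fix $z\in\supp u$ in the interior of a face and let $Q_j^\pm$, $0\leq j\leq m$, be the cubes containing $z^\pm$. We use formal sums of oriented edges with $\partial[Q,Q']=Q-Q'$ and $[Q,Q]=0$. Put $H_j:=[Q_j^-,Q_j^+]$. Put $V_j^\pm:=[Q_j^\pm,Q_{j+1}^\pm]$ if both cubes are thin, and $V_j^\pm:=0$ otherwise. Telescoping as in Step~2 gives
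\[
 \sum_Q\big(\sigma_Q(z^-)-\sigma_Q(z^+)\big)Q=\partial\Big(H_m+\sum_{j<m}(V_j^--V_j^+)\Big).
\]
For $j<m$ let $s_j=1$ if $Q_j^\pm$ and $Q_{j+1}^\pm$ are all thin and $s_j=0$ otherwise, and let $s_m=1$. For each $j<m$ with $s_j=1$ we subtract the cycle $V_j^-+H_{j+1}-V_j^+-H_j$ from the sum in brackets. This does not change its boundary, and it leaves
\[
 \sum_{j<m}(1-s_j)(V_j^--V_j^+)+\sum_{j=1}^m(s_j-s_{j-1})H_j.
\]
Every edge that survives joins two critical cubes, one of which has $z$ on its boundary. Integrating the coefficients against $u\cdot\nu$ gives \eqref{eq:flow}.

\step{Step 4: Removing the circulation.} If $c$ is positive along a directed cycle, we subtract its minimum along that cycle. This preserves \eqref{eq:flow}, and after finitely many steps no such cycle is left. Then $c$ is a superposition, without cancellation, of simple directed paths, and the paths starting at $R$ have total weight $b(R)_+$. A path through $Q$ either starts in a given set $U\ni Q$ or enters it. Therefore
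\begin{align}\label{eq:cut}
 c_Q:=\max_{Q'}|c(Q,Q')|\leq\sum_{R\in U}|b(R)|+\sum_{R\in U,\,R'\notin U}|c(R,R')|\qquad(Q\in U\subseteq\cC).
\end{align}
On the other hand, Proposition~\ref{prop:pressure} yields
\[
 \Big|\sum P(Q)b(Q)\Big|=\frac12\Big|\sum c(Q,Q')\big(P(Q)-P(Q')\big)\Big|\lesssim\|F\|\Big(\sum_{Q\in\cC}\frac{c_Q^2}{|Q|}\Big)^{1/2}.
\]
In view of \eqref{eq:split} it remains to prove
\begin{align}\label{eq:goal}
 \sum_{Q\in\cC}\frac{c_Q^2}{|Q|}\lesssim\|\nabla u\|^2_{L^2(\{h\leq\eta\})}+\eta^2\|\nabla u\|^2+C_\eta\|g\|^2.
\end{align}

\step{Step 5: Deep cubes and large cubes.} Let $\Lambda\geq1$ belong to $\eta'=\eta e^{-1/\eta}$ as in Lemma~\ref{lem:torsion}. Let $d(Q)$ be the sum of $\gamma(x_Q,r)$ over the dyadic numbers $r\in[8\ell(Q),1]$, and call $Q$ \emph{deep} if $d(Q)>\Lambda$. Let $\chi$ be $1$ where $h\leq\eta'$, be $0$ where $h\geq\eta$, and be affine in $\log h$ in between. If $Q$ is deep, then $\chi=1$ on $B_Q$. By \eqref{eq:flow}, Lemma~\ref{lem:Hardy} and \eqref{eq:torsion},
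\[
 \sum_{Q\text{ deep}}\frac{c_Q^2}{|Q|}\lesssim\|\nabla(\chi u)\|^2\lesssim\|\nabla u\|^2_{L^2(\{h\leq\eta\})}+\eta^2\|\nabla u\|^2.
\]
Fix $j_0\geq11$ with $\Lambda2^{-j_0}\leq\eta^2$. Let $\sigma>0$ be the absolute constant determined in Step~6, and fix $J$ with
\begin{align}\label{eq:harmonic}
 \sum_{j=j_0}^J\frac\sigma j>\Lambda.
\end{align}
Taking $U=\cC$ in \eqref{eq:cut} gives $c_Q\lesssim\|g\|$, because $\sum_{R\in\cC}|R|\lesssim1$ by Lemma~\ref{lem:packing}. So the cubes with $\ell(Q)>2^{-J}$ contribute at most $C_\eta\|g\|^2$ to \eqref{eq:goal}.

\step{Step 6: Enclosing the remaining cubes.} Let $\cC'$ consist of the critical cubes with $d(Q)\leq\Lambda$ and $\ell(Q)\leq2^{-J}$, and let $Q\in\cC'$. By \eqref{eq:harmonic} there is $j=j(Q)\in[j_0,J]$ such that
\[
 \gamma(x_Q,r)\leq\sigma/j,\qquad r:=2^j\ell(Q).
\]
For $\rho\in(r/4,r/2)$ say that $R\in\cC$ \emph{lies on} the sphere $\partial B(x_Q,\rho)$ if $\ell(R)\leq2^{-10}r$ and $x_R$ is within distance $3\ell(R)$ of that sphere. We claim that for some $\rho$ all cubes lying on the sphere satisfy $\ell(R)\leq2^{-10j}r$.

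Let $\varphi$ be the equilibrium potential belonging to $\gamma(x_Q,r)$. If $R$ lies on the sphere, then \eqref{eq:growth} for $1-\varphi$ gives $\varphi\gtrsim\gamma_R\gtrsim1$ on $B(x_R,256\ell(R))$. If the claim fails, each of the spheres therefore contains a cap of radius $2^{-10j}r$ on which $\varphi\gtrsim1$. These spheres have dimension at most two, so the capacity of such a cap decays at most logarithmically:
\[
 \int_{\partial B(x_Q,\rho)}|\nabla\varphi|^2+r^{-2}\varphi^2\gtrsim\frac{r^{n-3}}{j}.
\]
This is the only essential use of $n\leq3$. Integrating over $\rho$ and using Poincar\'e's inequality gives $\gamma(x_Q,r)\gtrsim1/j$, a contradiction if $\sigma$ is small.

With this $\rho$ let $U$ be the set of $R\in\cC$ with $\ell(R)\leq2^{-10}r$ and $x_R\in B(x_Q,\rho)$. It contains $Q$. For small $\sigma$ it contains no cube of side length exactly $2^{-10}r$, by \eqref{eq:doubling}. Consequently, every $R\in U$ with a critical neighbor outside $U$ lies on the sphere. These cubes have total volume $\lesssim2^{-10j}r^n$, while $\sum_{R\in U}|R|\lesssim r^n$ by Lemma~\ref{lem:packing}. Now \eqref{eq:cut}, \eqref{eq:flow} and the Cauchy--Schwarz inequality give
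\begin{align}\label{eq:local}
 \frac{c_Q^2}{|Q|}\lesssim2^{nj}\sum_{R\in\cC,\ x_R\in B(x_Q,2^j\ell(Q))}\Big(\frac{b(R)^2}{|R|}+2^{-10j}a_R(u)^2\Big).
\end{align}

\step{Step 7: Conclusion of the proof.} Fix $j\in[j_0,J]$ and a point $y$, and consider finitely many $Q\in\cC'$ with $y\in B(x_Q,2^j\ell(Q))$. At most $C2^{nj}$ of them have a given size. If $Q_0$ is a smallest one, then \eqref{eq:doubling} gives $\gamma(x_{Q_0},2^{j+2}\ell(Q))\gtrsim2^{-nj}$ for each of them. Since $d(Q_0)\leq\Lambda$, at most $C2^{nj}\Lambda$ different sizes occur. So there are at most $C2^{2nj}\Lambda$ such cubes.

Summing \eqref{eq:local} and using $3n\leq9$, we arrive at
\[
 \sum_{Q\in\cC'}\frac{c_Q^2}{|Q|}\lesssim\Lambda\sum_{j=j_0}^J2^{9j}\big(\|g\|^2+2^{-10j}\|\nabla u\|^2\big)\lesssim C_\eta\|g\|^2+\eta^2\|\nabla u\|^2.
\]
This completes the proof of \eqref{eq:goal}.
\end{proof}

\section{Proof of the main result}\label{Sec:Proof}

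\noindent We prove parts (i) and (ii) by penalizing the divergence. We use the following standard consequence of expanding $\mathfrak a(u_k+tz_k)$. If $\mathfrak a$ on $X_k$ converges, then a sequence $X_k\ni u_k\wto u$ is optimal if and only if
\begin{align}\label{eq:orth}
 \mathfrak a(u_k,z_k)\to0\qquad\text{whenever }X_k\ni z_k\wto0.
\end{align}
In particular, linear combinations of optimal sequences are optimal.

Let $X:=H^1_0(O)\cap L^2(\mu)$. Choose a dense sequence $(v_i)$ in this separable Hilbert space and put $A:=\bigcup_i\{v_i\neq0\}$. Then $\mu$ is $\sigma$-finite on $A$, and the elements of $X$ vanish $\mu$-almost everywhere outside $A$. Since $X$ is stable under multiplication by smooth functions, it is dense in $L^2(A,\mu)$.

\step{Step 1: The penalized problems.} This step is a special case of the theory in \cite{CG,DMT}, and we include the short argument. Pass to a subsequence along which, for every $\lambda\in\mathbb N$, the form $\mathfrak a_\lambda(u):=\|\nabla u\|^2+\lambda\|\Div u\|^2$ on $H^1_0(\Omega_k)^n$ converges. Write the limit as $\mathfrak a_\lambda+G_\lambda$. Then $G_\lambda(u)$ is the least possible value of $\lim\mathfrak a_\lambda(u_k-u)$ for $H^1_0(\Omega_k)^n\ni u_k\wto u$. So $G_\lambda$ increases with $\lambda$, and
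\[
 \int|u|^2\d\mu\leq G_\lambda(u)\leq(1+\lambda)\int|u|^2\d\mu.
\]
Let $\chi$ be smooth and let $u_k$, $v_k$ be optimal for $u,v\in X^n$. By \eqref{eq:orth} and Rellich's theorem, $\chi u_k$ is optimal for $\chi u$. Since $G_\lambda(u,v)=\lim\mathfrak a_\lambda(u_k-u,v_k-v)$, it follows that $G_\lambda(\chi u,v)=G_\lambda(u,\chi v)$. Thus the bounded operator on $L^2(A,\mu)^n$ representing $G_\lambda$ commutes with multiplication by smooth functions, and hence by bounded Borel functions. It is therefore given by a symmetric matrix field $M_\lambda\geq I$, which increases with $\lambda$.

\step{Step 2: The bound $M_\lambda\leq c_nI$.} Let $e\in S$ and $v\in X$, and put $v':=\min(1,3v_+)$ and $v'':=\min(1,(3v-1)_+)$. Let $y_k\in H^1_0(\Omega_k)$ be optimal for $v'$ in the scalar problem. The functions $\varphi_k:=\min(1,(v'-y_k)_+)$ satisfy
\[
 \|\varphi_k\|\to0,\qquad\limsup\|\nabla\varphi_k\|^2\leq\int(v')^2\d\mu,
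\]
and $\varphi_k=1$ quasi-everywhere on $\{v''>0\}\setminus\Omega_k$. By quasi-continuity we can modify $\varphi_k$ by at most $1/k$ in $H^1$ so that it equals $1$ on an open neighborhood of this set.

Let $Z_k$ be the field from Lemma~\ref{lem:shadow}. By the Havin--Bagby theorem, $v''(e-Z_k)\in H^1_0(\Omega_k)^n$. The $Z_k$ are bounded and tend to $0$ in $L^2(O)$ by \eqref{eq:shadow}, so $|Z_k||\nabla v''|\to0$ in $L^2$. As $\Div Z_k=0$, we obtain
\[
 G_\lambda(v''e)\leq\limsup\mathfrak a_\lambda(v''Z_k)\leq c_n\int(v')^2\d\mu.
\]
Letting $v$ tend in $L^2(\mu)$ to the indicator function of a set $A'\subseteq A$ of finite measure gives $\int_{A'}M_\lambda e\cdot e\d\mu\leq c_n\mu(A')$.

\step{Step 3: The bound for the trace.} Let $y_k$ be optimal for $v\in X$ in the scalar problem, and let $u_k$ be $\mathfrak a_\lambda$-optimal for $u\in X^n$. Put $r_k=v-y_k$ and $z_k=u-u_k$. By \eqref{eq:orth} for the scalar problem, $\int\nabla r_k\cdot\nabla(z_k\cdot e_i)\to\int v\,u\cdot e_i\d\mu$. The Cauchy--Schwarz inequality on the Fourier side gives
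\[
 \Big|\int\nabla r_k\cdot\nabla(z_k\cdot e_i)\Big|^2\leq\mathfrak a_\lambda(z_k)\,s_{k,i},\qquad s_{k,i}:=\|\nabla r_k\|^2-\frac{\lambda}{1+\lambda}\|\partial_ir_k\|^2.
\]
Letting first $k\to\infty$ and then $u\to vM_\lambda^{-1}e_i$ in $L^2(\mu)$, we find $\int v^2M_\lambda^{-1}e_i\cdot e_i\d\mu\leq\liminf_k s_{k,i}$. Now sum over $i$ and use $\|\nabla r_k\|^2\to\int v^2\d\mu$. Since $v$ was arbitrary, $\tr M_\lambda^{-1}\leq n-\lambda/(1+\lambda)$ almost everywhere on $A$.

Put $M:=\lim_\lambda M_\lambda$ on $A$, and $M:=\frac n{n-1}I$ outside $A$ and on the exceptional null set. Then $M$ satisfies the bounds in (i). For $n=2$ its eigenvalues are at most $2$ and their reciprocals add up to at most $1$, so $M=2I$.

\step{Step 4: Asymptotically solenoidal sequences.} Let $\cE$ be given by \eqref{eq:limit}. If $H^1_0(\Omega_k)^n\ni u_k\wto u$ and $\|\Div u_k\|\to0$ along a subsequence, then Step~1 and monotone convergence give
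\begin{align}\label{eq:liminf}
 \liminf\|\nabla u_k\|^2\geq\sup_\lambda\big(\mathfrak a_\lambda(u)+G_\lambda(u)\big)=\cE(u).
\end{align}
This contains the lower bound required in (i). Conversely, let $\cE(u)<\infty$. A diagonal choice among the $\mathfrak a_\lambda$-optimal sequences gives $H^1_0(\Omega_k)^n\ni u_k\wto u$ with $\|\Div u_k\|\to0$ and $\|\nabla u_k\|^2\to\cE(u)$. With $h_k$ the torsion function of $\Omega_k$, we claim that
\begin{align}\label{eq:tight}
 \lim_{\eta\to0}\limsup_{k\to\infty}\int_{\{h_k\leq\eta\}}|\nabla u_k|^2=0.
\end{align}
Otherwise, along a subsequence, the integrals over $\{h_k\leq\eta_k\}$ exceed some $c>0$, where $\eta_k\to0$. Let $\chi_k$ be $0$ where $h_k\leq\eta_k$, be $1$ where $h_k\geq\sqrt{\eta_k}$, and be affine in $\log h_k$ in between. By \eqref{eq:torsion}, both $|u_k||\nabla\chi_k|$ and $(1-\chi_k)u_k$ tend to $0$ in $L^2$. Hence $\chi_ku_k\wto u$ and $\|\Div(\chi_ku_k)\|\to0$, while $\limsup\|\nabla(\chi_ku_k)\|^2\leq\cE(u)-c$. This contradicts \eqref{eq:liminf}.

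\step{Step 5: Conclusion of (i) and (ii).} Apply Proposition~\ref{prop:key} to $u_k$, and let first $k\to\infty$ and then $\eta\to0$. By \eqref{eq:tight} there are $\tilde u_k\in V(\Omega_k)$ with $\|\nabla(u_k-\tilde u_k)\|\to0$. They form an optimal sequence for $u$, which proves (i). For $n=2$ the limit does not depend on the subsequence, which proves (ii). \hfill$\square$

\section{A counterexample}\label{Sec:Example}

\noindent We prove part (iii), so let $n\geq4$. The obstacle consists of two distant clouds of hollow balls. Each ball has a small opening at its top, and all balls are connected by a tree of pipes. A vertical flow creates a large pressure at the openings. If the flow has the same direction in both clouds, these pressures balance. If the directions are opposite, fluid passes through the pipes and the energy drops.

We use repeatedly that in a John domain $\Div v=g$ can be solved in $H^1_0$ for $g\in L^2$ of mean zero, with a bound that depends only on the John constant \cite{ADM}.

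Fix $\beta\in(\frac{n-1}{n+1},1)$ and $s\in(1+\beta(n-3),n-2)$. The second interval is non-empty because $n>3$. We shall choose, in this order, a small $\ep$, a large power of two $K$, and small numbers $\tau$ and $\rho$. Implicit constants do not depend on them. For large $k$ and $0\leq j\leq k$ put
\[
 a:=\frac{2^{-k}}{4K},\quad N:=a^{2-n},\quad N_j:=\min\big(2^{(n-1)j},N2^{-\lfloor s(k-j)\rfloor}\big),\quad r_j:=\tau a2^{\beta(k-j)}.
\]
Then $N_0=1$, $N_k=N$, and $N_{j+1}/N_j$ is an integer between $1$ and $2^{n-1}$.

Let $O=B(0,20n)$. In the hyperplane $\{x_n=0\}$ take two $(n-1)$-dimensional unit cubes with centers $x^\pm=\pm10ne_1$. In each of them select $N_j$ dyadic subcubes of generation $j$, by keeping $N_{j+1}/N_j$ children of every selected cube. The $2N$ centers $x_i$ of generation $k$ are called \emph{leaves}.

To a selected cube $Q$ we attach the vertex $x_Q-\ell(Q)e_n$. We join each vertex of generation $j<k$ to those of its children by segments of generation $j$. We also join the two roots by a segment of generation $0$, the \emph{trunk}, and each vertex of generation $k$ to its leaf by a segment of generation $k$. Let $T_k$ be the union of the balls $B(x_i,a)$ and the open $r_j$-neighborhoods of the segments of generation $j$. Let $\Sigma_i\subseteq\partial B(x_i,a)$ be the open cap of radius $\rho a$ around $x_i+ae_n$, with outer normal $\nu$. The solid and the hollow obstacle give rise to
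\[
 \Omega_k^0:=O\setminus\cl{T_k},\qquad\Omega_k:=\Omega_k^0\cup T_k\cup\bigcup_i\Sigma_i.
\]
Along a subsequence their Stokes energies converge to forms $\cE^0$ and $\cE$. The balls $B_i:=B(x_i,Ka)$ are disjoint, and $T_k\cap B_i$ consists of $B(x_i,a)$ and a vertical pipe of radius $\tau a$ below it.

\step{Step 1: Flows in trees.} A unit flux can be carried along a pipe of length $\ell$ and radius $r\leq\ell$, from a smooth bump at one end to a bump at the other, by a field with Dirichlet integral $\lesssim\ell r^{-n-1}$. Let numbers $q_i$ with $\sum q_i=0$ be prescribed at the leaves. A pipe of generation $j$ serves at most $N/N_j$ leaves, and the pipes have bounded overlap. So these sources are balanced by a field supported in the pipes whose Dirichlet integral is at most a multiple of
\begin{align}\label{eq:real}
 \sum_j\frac N{N_j}\,2^{-j}r_j^{-n-1}\sum_iq_i^2\leq C_{K,\tau}\,a^{-n}\sum_iq_i^2.
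\end{align}
Here we used $N/N_j\leq C_K2^{(n-2)(k-j)}$ and $\beta(n+1)>n-1$.

We repeat this construction in the fluid above the obstacle, with vertices $x_Q+\ell(Q)e_n/8$ and radii $2^{-j}/64$. The bumps $\psi_i$ at the last vertices have mass one and lie in the upper halves of the $B_i$. Since $N/N_j\leq2^{(n-1)(k-j)}$, we obtain $\zeta^*\in H^1_0(\Omega^0_k)^n$ with
\begin{align}\label{eq:virtual}
 \Div\zeta^*=\sum_iq_i\psi_i,\qquad\|\nabla\zeta^*\|^2\lesssim(Ka)^{-n}\sum_iq_i^2.
\end{align}
If $a^{-n}\sum q_i^2$ stays bounded as $k\to\infty$, then the contribution of each fixed generation tends to $0$, and therefore $\zeta^*\wto0$.

\step{Step 2: The fields $u^\pm$.} Cutting off around the balls and pipes, we find $\varphi_k$ equal to $1$ near $\cl{T_k}$ with $\|\varphi_k\|\to0$ and
\[
 \|\nabla\varphi_k\|^2\lesssim Na^{n-2}+\sum_jN_j2^{-j}r_j^{n-3}\lesssim1+K\tau^{n-3}.
\]
Here we used $s>1+\beta(n-3)$. We require $K\tau^{n-3}\leq1$. Let $Z_k$ be the field from Lemma~\ref{lem:shadow} with $e=e_n$. Multiply $e_n-Z_k$ by a cut-off function that equals $1$ on $B(x^\pm,n)$ and is supported in $B(x^\pm,2n)$. Correct the divergence in the shell between these balls with the trunk removed, which is a John domain uniformly in $k$. Along a subsequence the resulting fields converge weakly to fields $u^\pm$ with
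\[
 u^\pm=e_n\text{ on }B(x^\pm,n),\qquad\supp u^\pm\subseteq\cl B(x^\pm,2n),\qquad\cE^0(u^\pm)\lesssim1.
\]
Optimal sequences $u_k^\pm\in V(\Omega_k^0)$ for $u^\pm$ tend to $0$ in $L^2$ outside $B(x^\pm,2n)$. By the same cut-off and correction in a larger shell, we may assume that they are supported in $\cl B(x^\pm,4n)$. Hence
\begin{align}\label{eq:solid}
 \cE^0(u^++u^-)=\cE^0(u^+-u^-).
\end{align}

Fix a sign and let $w_k:=u_k^+\pm u_k^-$, which is optimal for $u^+\pm u^-$. Let $\sigma_ie_n$ be the value of $u^+\pm u^-$ near $x_i$. In each $B_i\cap\Omega^0_k$ we replace $w_k$ by the solution of the homogeneous Stokes system with the same boundary values. This does not increase the energy and does not change the weak limit. We normalize the pressures $p_i$ by $\int p_i\psi_i=0$.

\step{Step 3: The force at the openings.} Put $\kappa:=n(n-2)/(n-1)$. We claim that the parameters can be chosen such that
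\begin{align}\label{eq:traction}
 \limsup_{k\to\infty}\frac1N\sum_i\sup_{\Sigma_i}\big|a(\partial_\nu w_k-p_i\nu)-\sigma_i\kappa\nu\big|^2\lesssim\ep^2.
\end{align}
Let $t(U)$ denote $\partial_\nu W-p\nu$ on the unit sphere for the classical Stokes flow $W$ past the unit ball with velocity $U$ at infinity. Its pressure is $p=-\kappa U\cdot y/|y|^n$. The vector $\partial_\nu W$ is tangential, and for $U=e_n$ it vanishes at the pole by symmetry. So $|t(e_n)-\kappa\nu|\leq\ep$ on the cap of radius $\rho$, if $\rho$ is small.

Now let $(W,p)$ be any solution in the rescaled set $(B_i\cap\Omega_k^0-x_i)/a$ that vanishes on the obstacle, with the above normalization of the pressure. Let $\cl W$ be the mean of $W$ over $B(0,K)$. If $K$ is large and $\tau$ is small, then
\begin{align}\label{eq:cell}
 |\partial_\nu W-p\nu-t(\cl W)|\leq\ep\|\nabla W\|_{L^2(B(0,K))}
\end{align}
on the cap of radius $\frac12$. If not, take counterexamples with $K\to\infty$, $\tau\to0$ and $\|\nabla W\|=1$. Then $W-\cl W$ is bounded in $L^{2n/(n-2)}$, and hence $\cl W$ is bounded. The pressure is bounded in $L^2$ on the upper half of $B(0,K)\setminus\cl B(0,1)$, which is a John domain uniformly in $K$. Every solenoidal test field outside the unit ball is an $H^1$-limit of solenoidal fields that vanish on the pipe, as one sees by cutting off at the scale $\tau$ and correcting the divergence. So a subsequence converges weakly to a solution outside the unit ball with finite Dirichlet integral and velocity $\lim\cl W$ at infinity. This is the classical flow, and boundary regularity \cite[Ch.~IV and V]{Ga} gives uniform convergence of $\partial_\nu W-p\nu$ on the cap. This is a contradiction.

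We apply \eqref{eq:cell} to $W_i=w_k(x_i+a\,\cdot)$, noting that $\sum_i\|\nabla W_i\|^2\lesssim a^{2-n}=N$. It remains to compare $\cl{W_i}$ with $\sigma_ie_n$. Consider the means of $w_k$ over the balls $B(x_Q,n\ell(Q))$, where $Q$ runs through the selected cubes containing $x_i$. By Poincar\'e's inequality, the increment from generation $j$ to $j+1$ has root mean square over $i$ at most a multiple of
\[
 \big(2^{(n-2)j}/N_j\big)^{1/2}\leq2^{-j/2}+K^{1-n/2}2^{-(n-2-s)(k-j)/2}.
\]
For fixed $j\geq2$ the means tend to $\sigma_ie_n$ as $k\to\infty$. Since $s<n-2$, it follows that $\limsup N^{-1}\sum_i|\cl{W_i}-\sigma_ie_n|^2\lesssim K^{2-n}$. We require $K^{2-n}\leq\ep^2$ and obtain \eqref{eq:traction}.

\step{Step 4: The first variation.} Let $V(\Omega_k)\ni\zeta_k\wto0$ and $q_i:=\int_{\Sigma_i}\zeta_k\cdot\nu$. Since $\zeta_k$ vanishes on the sphere around $\Sigma_i$,
\begin{align}\label{eq:mouth}
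 \int_{\Sigma_i}|\zeta_k|\lesssim(\rho a)^{n/2}\|\nabla\zeta_k\|_{L^2(B_i)}.
\end{align}
Cutting off at the scale $a$ and correcting the divergence, we find $\zeta_{k,i}$ on the upper half of $B_i\setminus\cl B(x_i,a)$ that equals $\zeta_k$ on $\Sigma_i$, vanishes on the rest of the boundary, and satisfies $\Div\zeta_{k,i}=-q_i\psi_i$ and $\|\nabla\zeta_{k,i}\|\leq C_K\|\nabla\zeta_k\|_{L^2(B_i)}$. The restriction of $\zeta_k-\sum_i\zeta_{k,i}$ to $\Omega^0_k$ lies in $H^1_0$ and has divergence $\sum q_i\psi_i$. In particular, $\sum q_i=0$.

Subtracting $\zeta^*$ from \eqref{eq:virtual} yields a weakly null sequence in $V(\Omega_k^0)$, to which \eqref{eq:orth} applies. By \eqref{eq:mouth} we have $\|\nabla\zeta^*\|\lesssim\ep\rho^{n/2}\|\nabla\zeta_k\|$. Moreover,
\[
 \int\nabla w_k:\nabla\zeta_{k,i}=-\int_{\Sigma_i}(\partial_\nu w_k-p_i\nu)\cdot\zeta_k.
\]
Together with \eqref{eq:traction} and \eqref{eq:mouth} this gives
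\begin{align}\label{eq:variation}
 \Big|\int\nabla w_k:\nabla\zeta_k+\frac\kappa a\sum_i\sigma_iq_i\Big|\lesssim\ep\rho^{n/2}\|\nabla\zeta_k\|+o(1).
\end{align}

\step{Step 5: Conclusion of (iii).} For $u^++u^-$ all $\sigma_i$ equal $1$, so the sum in \eqref{eq:variation} vanishes. Every competing sequence in $V(\Omega_k)$ has the form $w_k+\zeta_k$, and therefore
\[
 \cE(u^++u^-)\geq\cE^0(u^++u^-)-C\ep^2\rho^n.
\]

For $u^+-u^-$ the $\sigma_i$ add up to zero, and we construct $\zeta_k$ with $q_i=\sigma_ia^{n-1}$. The fluxes are brought to the centers $x_i$ through the pipes as in \eqref{eq:real}. They pass through the openings along cones of fixed aperture, continue to the bumps $\psi_i$, and return as in \eqref{eq:virtual}. This gives $V(\Omega_k)\ni\zeta_k\wto0$ with
\[
 \|\nabla\zeta_k\|^2\lesssim Na^{n-2}(C_{K,\tau}+\rho^{-n})\lesssim\rho^{-n},
\]
provided $\rho$ is small. By \eqref{eq:variation} we have $\int\nabla w_k:\nabla\zeta_k\leq-\kappa$ for small $\ep$ and large $k$. Testing with $w_k+t\zeta_k$, where $t$ is a small multiple of $\rho^n$, we obtain
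\[
 \cE(u^+-u^-)\leq\cE^0(u^+-u^-)-c\rho^n.
\]
The constants $c$ and $C$ do not depend on the parameters. If $C\ep^2<c$, then \eqref{eq:solid} shows that $\cE(u^+-u^-)<\cE(u^++u^-)$. \hfill$\square$

\end{document}
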